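\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{example}[Thm]{Example}
\newtheorem{remark}[Thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\hg}{\widehat{\mathfrak{g}}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}

\begin{document}

\title{\bf A Weyl character formula for real and imaginary modules over quantum affine algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the cluster algebra of Hernandez and Leclerc controls the $q$-characters of all simple finite-dimensional $U_q(\hg)$-modules, real or imaginary. The $q$-character of $L(m)$ is a wall-crossing transform of $m$ times a correction factor. The transform is determined by Kirillov-Reshetikhin $q$-characters, and the correction factor has nonnegative coefficients bounded independently of $m$. Along the powers of $m$ this factor tends to the inverse of a Weyl denominator. In the isotropic case we express the denominator as a product whose exponents are given by refined Donaldson-Thomas invariants. The results hold in types $A$, $B$, $C$, $D$, $E$. In types $F_4$ and $G_2$ they hold for the specialized $(q,t)$-characters.
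\end{abstract}

\setcounter{tocdepth}{1}
{\footnotesize \tableofcontents}

\section{Introduction}

Let $U_q(\hg)$ be the untwisted quantum affine algebra attached to a complex simple Lie algebra $\g$, where $q$ is not a root of unity. Its simple finite-dimensional modules $L(m)$ are labelled by dominant monomials $m$, and a basic problem is to describe their $q$-characters \cite{FR}.

In \cite{HL2}, Hernandez and Leclerc identified the Grothendieck ring of a large tensor category $\mathcal{C}^-$ of such modules with a cluster algebra. They computed the $q$-characters of the Kirillov-Reshetikhin modules by mutations, and they conjectured that the cluster monomials are the classes of the \emph{real} simple modules, those whose tensor square is simple. It is now known that cluster monomials are classes of real simple modules \cite{Q1,KKOP}. For recent progress on the converse, see \cite{Sa}.

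This leaves out the \emph{imaginary} modules, discovered by Leclerc \cite{Le} (see \cite{LP} for a recent study). No sequence of mutations produces them. Their $q$-characters can be calculated one at a time by an algorithm of Kazhdan-Lusztig type \cite{N,H1}, whose validity is established for every $\g$ other than $F_4$ and $G_2$ \cite{N,FHOO1,FQ}. But the algorithm says little about the way $\chi_q(L(m))$ depends on $m$. For $\g$ itself, this information comes from Weyl's formula. The character of $V(\lambda)$ is $e^\lambda$ times a series with nonnegative coefficients. These coefficients are bounded independently of $\lambda$, and the series tends to the inverse of a product over positive roots when $\lambda$ goes to infinity along a ray.

In this paper we prove that $q$-characters have the same shape, provided that $e^\lambda$ is replaced by a suitable transform $\varphi_m(m)$ of the highest monomial. The automorphism $\varphi_m$ is a wall-crossing transformation in the sense of \cite{KS,GHKK}. It plays the part of a possibly infinite sequence of mutations leading to $m$, and it is determined by finitely many Kirillov-Reshetikhin $q$-characters. Our first main result (Theorem~\ref{thm1}) states that, for \emph{every} $m$,
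\[
\chi_q^-(L(m))=\varphi_m(m\,R_m),
\]
where $R_m$ is a series with nonnegative integer coefficients whose sum in degree $k$ is at most $C^k$. The constant $C$ depends only on $\g$ and on the range of spectral parameters. It follows that there is a fixed polydisc on which $\varphi_m(m)$ approximates $\chi_q^-(L(m))$ with relative error at most $1/3$, however large $m$ is. The approximation is exact if and only if $L(m)$ is real.

Our second main result (Theorem~\ref{thm2}) determines the limit $1/\Delta_m$ of $R_{m^N}$. When the walls through $m$ commute with each other, we find
\[
\Delta_m=\prod_{e}\prod_{n\ge 1}\bigl(1+(-1)^n y^e\bigr)^{(-1)^{n+1}\lfloor (n+1)^2/4\rfloor\,\Omega_{e,n}},
\]
where $\Omega_{e,n}$ is the refined Donaldson-Thomas invariant of dimension vector $e$ and spin $n/2$. Thus the role of the positive roots is taken by the states of positive spin. The corresponding partition function gives the stable composition multiplicities of $L(m^N)\otimes L(m^{N'})$ (Theorem~\ref{thm3}), and so it measures the failure of $L(m)$ to be real.

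The closest earlier results concern the Kronecker quiver. There the basis elements on the imaginary ray are Chebyshev polynomials of the second kind \cite{BZ}, and our formula is the leading part of Weyl's formula for $SL_2$. The limits of $q$-characters studied in \cite{HJ} are of another kind, since they lengthen a Kirillov-Reshetikhin string and only involve real modules.

The proofs use the triangular bases of Qin \cite{Q1,Q2} and the positivity of their structure constants \cite{VV,FHOO1}. We claim no priority for two of the intermediate steps. The first is a congruence between $(q,t)$-characters and a product of quantum dilogarithms. Congruences of this shape are expected by physicists for line defects and the spectrum generator, see \cite{AG,Ga}. The second is positivity in all charts of the scattering diagram, a property singled out by Davison and Mandel \cite{DM}. We obtain it by adapting the argument used for cluster charts in \cite{HL1}.

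The results have limits. We do not prove that real modules are cluster monomials. Our analytic estimates hold on a small polydisc, so they do not give dimensions. In types $F_4$ and $G_2$ our statements concern $(q,t)$-characters at $t=1$, which are only conjectured to be the simple $q$-characters.

The paper is organized as follows. Section~\ref{sect2} introduces the automorphisms $\varphi_m$ (\S\ref{ssect-wall}) and collects the known facts that we need (\S\ref{ssect-qt}). In Section~\ref{sect3} we state and prove the uniform formula. In Section~\ref{sect4} we define and calculate the Weyl denominators. Section~\ref{sect5} contains the application to tensor products, and some comments on other cluster algebras.

\section{Definitions and notation}\label{sect2}

\subsection{Quivers}

We follow the notation of \cite{HL2}. Let $I$ be the vertex set of the Dynkin diagram of $\g$, and let $d_i\ (i\in I)$ be the minimal symmetrizers of its Cartan matrix. Let $G^-$ be the semi-infinite quiver of \cite[\S2.1]{HL2}. Its vertex set $W^-\subset I\times\Z_{\le0}$ is a finite union of columns $(i,r),(i,r-2d_i),\ldots$, and two vertices are joined by at most one arrow. The initial cluster variables are
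\[
z_{i,r}=\prod_{a\ge0,\ r+2ad_i\le0}Y_{i,\,r+2ad_i},\qquad ((i,r)\in W^-).
\]
We fix an integer $\ell\ll0$ and put $J=\{(i,r)\in W^-\mid r\ge\ell\}$. The lowest vertex of each column of $J$ is declared frozen, and $K\subset J$ denotes the set of the other vertices. For $p=(i,r)\in K$ put
\[
y_p=\prod_{p\to j}z_j\prod_{j\to p}z_j^{-1}=\prod_{j\in J}z_j^{b_{jp}}.
\]
By \cite[Lemma 4.15]{HL2}, this is the inverse root monomial $A_{i,r-d_i}^{-1}$. The $y_p$ are algebraically independent, so the matrix $B=(b_{jp})$ defines an injection of $\Z^K$ into $M=\Z^J$.

For $g\in M$ and $e,f\in\N^K$ we write
\[
|e|=\sum_{p\in K}e_p,\qquad \pair{g}{e}=\sum_{p\in K}g_pe_p,\qquad \{e,f\}=\pair{Be}{f},\qquad \|g\|=\max_{p\in K}|g_p|.
\]
We call $|e|$ the \emph{depth} of $e$. The form $\{\cdot,\cdot\}$ is skew-symmetric, and
\begin{equation}\label{beta}
|\{e,f\}|\le\beta\,|e|\,|f|
\end{equation}
with $\beta=1$. (We keep the letter $\beta$ in view of \S\ref{ssect-other}.) We denote by $\varepsilon_j\ (j\in J)$ the standard basis of $M$, and we put $\rho=\sum_{p\in K}\varepsilon_p$.

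\subsection{$q$-characters}

Throughout, $m$ is a dominant monomial in the variables $Y_j\ (j\in J)$. Its $g$-vector $g(m)\in M$ is defined by $m=z^{g(m)}$. The truncated $q$-character \cite[\S3.2.2]{HL2} of $L(m)$ has the form
\[
\chi_q^-(L(m))=m\,P_m(y),
\]
where $P_m$ is a polynomial in the $y_p$ with constant term $1$. It is the complete $q$-character if $m$ only involves variables $Y_{i,r}$ with $r\le-h^\vee\max_i d_i$, where $h^\vee$ is the dual Coxeter number. Since $\ell$ is arbitrary, truncation causes no loss of generality.

\subsection{Wall-crossing transforms}\label{ssect-wall}

We work in the ring $\Z[z_j^{\pm1}]\otimes_{\Z[y]}\Z[[y]]$. Let $S\subset\N^K\setminus\{0\}$. A continuous automorphism of this ring is said to be \emph{supported on $S$} if it maps every $z_j$ into $z_j(1+\sum_{e\in S}\Z y^e)$.

For $p\in K$, let $p^\flat$ be the frozen vertex in the column of $p$. Then $m_p=z_{p^\flat}/z_p$ is the highest monomial of a Kirillov-Reshetikhin module. Let $\varphi$ be the automorphism which fixes the frozen variables and satisfies
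\[
\varphi(m_p)=\chi_q^-(L(m_p)),\qquad(p\in K).
\]
The right-hand sides are given by \cite[Theorem 3.1, Theorem 4.8]{HL2}.

For $\theta\in M$ there is a unique factorization
\begin{equation}\label{classfact}
\varphi=\varphi_\theta\circ\varphi'_\theta
\end{equation}
with $\varphi_\theta$ supported on $\{e\mid\pair{\theta}{e}<0\}$ and $\varphi'_\theta$ supported on $\{e\neq0\mid\pair{\theta}{e}\ge0\}$. Indeed, the coefficient of $y^e$ in $\varphi(z_j)/z_j$ must be the sum of the corresponding coefficients of the two factors and of an expression in coefficients of smaller depth. Exactly one of these two coefficients is allowed to be nonzero, so both are determined by induction.

\begin{Def}
For a dominant monomial $m$ we put
\[
\varphi_m=\varphi_{g(m)},\qquad F_m(y)=\frac{\varphi_m(m)}{m},\qquad u_p=\varphi_m(y_p)\quad(p\in K).
\]
\end{Def}

Note that $\varphi_{m^N}=\varphi_m$ and $F_{m^N}=F_m^N$ for $N\ge1$.

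\subsection{$(q,t)$-characters}\label{ssect-qt}

The truncated $(q,t)$-characters \cite{N,H1} belong to a quantum torus with basis $z^g\ (g\in M)$ and product
\[
z^gz^h=v^{\lambda(g,h)}z^{g+h}.
\]
Here $\lambda$ is a skew-symmetric form with values in $\frac12\Z$, and $v=t^{\pm1}$ is chosen so that $\lambda(g,Be)=\pair{g}{e}$. We put $y^e=z^{Be}$. Then
\begin{equation}\label{triple}
y^d\,z^{g+Be}\,y^f=v^{-\pair{g}{d}+\pair{g}{f}+\{d,e\}+\{d,f\}+\{e,f\}}\,z^{g+B(d+e+f)}.
\end{equation}

Our quiver has a maximal green sequence \cite{SW}. We fix one, with length $s$ and $c$-vectors $c_1,\ldots,c_s\in\N^K\setminus\{0\}$, and we put
\begin{equation}\label{defE}
\E=\mathbf{e}(y^{c_1})\cdots\mathbf{e}(y^{c_s}),\qquad\text{where}\quad \mathbf{e}(y)=\prod_{i\ge0}(1+v^{2i+1}y)^{-1}.
\end{equation}

After the frozen variables are inverted, the simple $(q,t)$-characters extend to a basis $(L_g)_{g\in M}$, in which $L_{g(m)}$ is the truncated $(q,t)$-character of $L(m)$. We shall use the following properties of this basis.

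\begin{Thm}[\cite{VV,Q1,Q2,FHOO1,FHOO2}]\label{known}\
\begin{itemize}
\item[\rm(L1)] $L_g$ is a finite sum $\sum_{e\in\N^K}c_ez^{g+Be}$, with $c_0=1$ and $c_e\in\Z[v+v^{-1}]$.
\item[\rm(L2)] $v^{-\lambda(g,h)}L_gL_h=\sum_{e\in\N^K}n^e_{g,h}\,L_{g+h+Be}$, with $n^e_{g,h}\in\N[v^{\pm1}]$.
\item[\rm(L3)] If $g_p\ge0$ for all $p\in K$, then $L_g=z^g$, and $n^e_{g,h}\in v\N[v]$ for all $h$ and all $e\neq0$.
\item[\rm(L4)] If $g_p\le0$ for all $p\in K$, then $L_g=\E\,z^g\,\E^{-1}$.
\end{itemize}
\end{Thm}

Let us indicate where these statements come from. By \cite[Theorem 5.16]{FHOO2}, the quantum Grothendieck ring is the quantum cluster algebra attached to a word in a simply laced Dynkin diagram, and truncated $(q,t)$-characters are Laurent expansions in the initial seed. For such an algebra, the Kazhdan-Lusztig basis built from the standard monomials is the common triangular basis \cite{Q1}, \cite[\S8]{Q2}. Properties (L1) and (L3) are part of the definition of a triangular basis. The positivity in (L2) is proved in \cite{VV} in the simply laced case and in \cite{FHOO1} in general. The basis contains the quantum cluster monomials \cite[Theorem 6.6]{FHOO2}, and (L4) is the usual expression of those of the last seed of the green sequence, see \cite{Ke}.

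If $\g$ is not of type $F_4$ or $G_2$, then $L_{g(m)}$ specializes at $v=1$ to $\chi_q^-(L(m))$ for every $m$ \cite{N,FHOO1,FQ}. For Kirillov-Reshetikhin modules this holds in all types \cite{FHOO2}. Hence, by (L4), conjugation by $\E$ specializes to $\varphi$.

From now on we assume that $\g$ is not of type $F_4$ or $G_2$. We return to these two types in \S\ref{ssect-other}.

\section{A uniform formula for the $q$-characters of simple modules}\label{sect3}

\subsection{Statement and examples}

Define the series $R_m=\sum_e r_{m,e}\,y^e$ by $\varphi_m^{-1}\bigl(\chi_q^-(L(m))\bigr)=m\,R_m$. Thus $r_{m,0}=1$ and
\begin{equation}\label{weyl}
P_m(y)=F_m(y)\,R_m(u).
\end{equation}

\begin{Thm}\label{thm1}\
\begin{itemize}
\item[\rm(a)] For every $m$, the $r_{m,e}$ are nonnegative integers, and
\[
\sum_{|e|=k}r_{m,e}\le(5s)^k,\qquad(k\ge0).
\]
\item[\rm(b)] There is $\eta>0$, depending only on $\g$ and $\ell$, with the following property. For every $m$, the series $F_m$ and $u_p$ converge on the polydisc $|y_p|<\eta\ (p\in K)$, where $F_m$ has no zero and
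\[
\left|\frac{P_m(y)}{F_m(y)}-1\right|\le\frac13 .
\]
In particular, no $P_m$ vanishes on this polydisc.
\item[\rm(c)] The module $L(m)$ is real if and only if $\chi_q^-(L(m))=\varphi_m(m)$.
\end{itemize}
\end{Thm}

\begin{remark}
The coefficients of $P_m$ of a given depth are unbounded as $m$ varies. By (a), the factor $F_m$ accounts for all of this growth. Up to a given depth, the pair $(\varphi_m,R_m)$ takes only finitely many values. So each coefficient of $P_m$ is the value at $g(m)$ of a polynomial taken from a finite list.
\end{remark}

\begin{remark}
The transform $F_m$ has a geometric meaning, which we shall not need. Write $\varphi_m^{-1}(z_j)=z_jZ_j(y)$, so that $Z_j=1$ for frozen $j$. Applying $\varphi_m$, we get
\begin{equation}\label{Zsystem}
y_p=u_p\prod_{j}Z_j(u)^{b_{jp}},\qquad F_m=\prod_jZ_j(u)^{-g_j(m)}.
\end{equation}
Let $A$ be the Jacobian algebra of \cite[\S4.1]{HL2}, restricted to the vertices of $K$. The vector $g(m)$ defines a stability condition on $A$-modules. By \cite{Br,Q3}, the series $Z_j$ enumerates the Euler characteristics of the corresponding moduli spaces of $A$-modules framed at $j$.
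\end{remark}

\begin{example}
Let $\g$ be of type $A_1$, with $J=\{0,-2,-4\}$ and $K=\{0,-2\}$. (We omit the index $i$.) Let $y_*$ be the quantum monomial which specializes to $y_0y_{-2}$. The pentagon identity gives
\[
\E=\mathbf{e}(y_{-2})\,\mathbf{e}(y_0)=\mathbf{e}(y_0)\,\mathbf{e}(y_*)\,\mathbf{e}(y_{-2}).
\]
For $m=Y_{-4}=z_{-4}/z_{-2}$, the automorphism $\varphi_m$ is induced by $\mathbf{e}(y_{-2})$, and $F_m=1+y_{-2}$. For $m=Y_{-4}Y_{-2}=z_{-4}/z_0$, it is induced by $\mathbf{e}(y_0)\mathbf{e}(y_*)$, and $F_m=1+y_0+y_0y_{-2}$. Both modules are real, and in both cases $F_m=P_m$. For an imaginary case, see Example~\ref{kronecker}.
\end{example}

\subsection{Proof of Theorem~\ref{thm1}}

We work with $(q,t)$-characters. The series $z^g\E^{-1}$ is a nonnegative combination of basis elements beginning with $L_g$. We show that it still dominates $L_g$ after wall-crossing, and that $g$ then enters only through nonnegative powers of $v$. The bound follows by giving $v$ a well chosen value in the interval $(0,1)$.

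\subsubsection{Pointed series}

For $g\in M$, let $\cS_g$ be the set of series $X=\sum_{e\in\N^K}X_e\,z^{g+Be}$ with coefficients $X_e\in\Z((v))$. We say that $X$ is
\begin{itemize}
\item \emph{pointed} if $X_0=1$;
\item \emph{symmetric} if $X_e\in\Z[v+v^{-1}]$ for every $e$;
\item \emph{small} if it is pointed and $X_e\in v\Z[[v]]$ for every $e\ne0$.
\end{itemize}
We write $X\ge0$ if every $X_e$ has nonnegative coefficients. A property holds \emph{up to depth $k$} if it holds for the coefficients with $|e|\le k$. The pointed series of $\cS_0$ form a group. By (L1), every $X\in\cS_g$ has a unique expansion $\sum_ea_eL_{g+Be}$, and each $a_e$ is a $\Z[v^{\pm1}]$-linear combination of finitely many coefficients of $X$.

\begin{Lem}\label{birkhoff}
Let $H\in\cS_0$ be pointed, and let $g\in M$. There is a unique pointed symmetric $X\in\cS_g$ such that $XH$ is small. Uniqueness also holds up to any given depth. If $\Gamma$ is the monoid generated by the support of $H$, then $X$ is supported on $\Gamma$, and the $X_e$ depend on $g$ only through the restriction of $\pair{g}{\cdot}$ to $\Gamma$.
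\end{Lem}

\begin{proof}
By (\ref{triple}),
\[
(XH)_e=X_e+\sum_{f\neq0}v^{\pair{g}{f}+\{e,f\}}X_{e-f}H_f .
\]
Since $\Z((v))=\Z[v+v^{-1}]\oplus v\Z[[v]]$, all the claims follow by induction on $|e|$.
\end{proof}

\begin{Prop}\label{congruence}
For every $g\in M$ we have
\begin{equation}\label{verma}
z^g\,\E^{-1}=L_g+\sum_{e\ne0}a_{g,e}\,L_{g+Be},\qquad a_{g,e}\in v\N[[v]].
\end{equation}
Moreover, $L_g\E$ is small.
\end{Prop}

\begin{proof}
Let $b=N\rho$ with $N\ge\|g\|$, and put $a=g+b$. By (L4),
\[
v^{\lambda(a,b)}\,z^aL_{-b}=v^{\lambda(a,b)}\,z^a\,\E\,z^{-b}\,\E^{-1}
=\Bigl(\sum_dv^{\pair{g}{d}+2N|d|}\,\E_d\,z^{g+Bd}\Bigr)\E^{-1}.
\]
When $N\to\infty$, each coefficient of the right-hand side tends $v$-adically to the corresponding coefficient of $z^g\E^{-1}$. By (L3), the left-hand side belongs to $L_g+\sum_{e\neq0}v\N[v]\,L_{g+Be}$. Passing to the limit gives (\ref{verma}).

We now have $L_g\E=z^g-\sum_{e\ne0}a_{g,e}L_{g+Be}\E$. If all the series $L_h\E$ are small up to depth $k-1$, this shows that they are all small up to depth $k$.
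\end{proof}

\subsubsection{Factorizations of $\E$}

Let $\theta\in M$. By induction on the depth, there is a unique factorization
\begin{equation}\label{fact}
\E=\E^-_\theta\,\E^0_\theta\,\E^+_\theta
\end{equation}
into pointed series whose nonconstant terms $y^e$ satisfy $\pair{\theta}{e}<0$, $\pair{\theta}{e}=0$ and $\pair{\theta}{e}>0$, respectively. We put
\[
\Phi_\theta(X)=\E^-_\theta\,X\,(\E^-_\theta)^{-1}.
\]

\begin{Lem}\label{factors}\
\begin{itemize}
\item[\rm(i)] In each of the three factors, the coefficient of $y^e$ has $v$-adic order at least $-\beta|e|^2/2$.
\item[\rm(ii)] Up to depth $k$, the series $\E^-_\theta$ depends only on the set of those $e$ for which $|e|\le k$ and $\pair{\theta}{e}<0$.
\item[\rm(iii)] The maps $\Phi_\theta^{\pm1}$ preserve symmetric series, and $\Phi_\theta$ specializes at $v=1$ to $\varphi_\theta$.
\end{itemize}
\end{Lem}

\begin{proof}
By (\ref{beta}), a product of terms satisfying the bound in (i) again satisfies it. The coefficients of $\mathbf{e}(y)$ lie in $\Z[[v]]$, so the bound holds for $\E$. A nonzero coefficient of a factor at $e$ equals $\E_e$ minus a sum of products of terms of smaller depth. This proves (i) by induction.

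The product $\E^0_\theta\E^+_\theta$ is supported on $\{e\mid\pair{\theta}{e}\ge0\}$. The induction which determines this product and $\E^-_\theta$ up to depth $k$ only uses the set appearing in (ii). This proves (ii).

For a pointed $H\in\cS_0$, write $Hz^hH^{-1}=\sum_e\alpha_{h,e}(H)\,z^{h+Be}$. Then
\begin{equation}\label{matrix}
\alpha_{h,e}(HH')=\sum_{f}\alpha_{h,f}(H')\,\alpha_{h+Bf,\,e-f}(H).
\end{equation}
For $H=\mathbf{e}(y^c)$, the nonzero $\alpha_{h,e}(H)$ are balanced Gaussian binomial coefficients with upper index $-\pair{h}{c}$. Hence $\alpha_{h,e}(\E)\in\Z[v+v^{-1}]$. By (\ref{matrix}), for $e\ne0$ this element is the sum of $\alpha_{h,e}(\E^-_\theta)$, $\alpha_{h,e}(\E^0_\theta)$, $\alpha_{h,e}(\E^+_\theta)$ and products of coefficients of smaller depth. At most one of the first three terms is nonzero, according to the sign of $\pair{\theta}{e}$. By induction they all lie in $\Z[v+v^{-1}]$.

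So $\Phi_\theta$ has a unitriangular matrix over $\Z[v+v^{-1}]$, and the same is true of its inverse. We may set $v=1$ in the three conjugations. This gives a factorization of $\varphi$ of the form (\ref{classfact}), and (iii) follows from the uniqueness of that factorization.
\end{proof}

\subsubsection{Stabilization}

For $\theta,g\in M$, let $D_{\theta,g}\in\cS_g$ be the pointed symmetric series such that $D_{\theta,g}\E^0_\theta$ is small. By Lemma~\ref{birkhoff}, the series $D_{\theta,N\theta+h}$ and $D_{\theta,h}$ have the same coefficients.

\begin{Prop}\label{stable}
If $N>\beta k^2/2+k\|h\|$, then $\Phi_\theta^{-1}(L_{N\theta+h})=D_{\theta,N\theta+h}$ up to depth $k$.
\end{Prop}

\begin{proof}
Put $g=N\theta+h$ and $X=\Phi_\theta(D_{\theta,g})$. By Lemma~\ref{factors}~(iii), $X$ is pointed and symmetric. We have
\[
X\E=\E^-_\theta\;T\;\E^+_\theta,
\]
where $T=D_{\theta,g}\E^0_\theta$ is small. Expand this product, and consider the term coming from $y^d$ in $\E^-_\theta$, $z^{g+Be}$ in $T$ and $y^f$ in $\E^+_\theta$, with $|d+e+f|\le k$. Suppose that $(d,f)\ne(0,0)$. Then $-\pair{\theta}{d}+\pair{\theta}{f}\ge1$, so that
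\[
-\pair{g}{d}+\pair{g}{f}\ge N-k\|h\|.
\]
By (\ref{triple}), (\ref{beta}) and Lemma~\ref{factors}~(i), the order of our term is at least
\[
N-k\|h\|-\frac{\beta}{2}\bigl(|d|+|e|+|f|\bigr)^2>0 .
\]
The remaining terms add up to $T$. Hence $X\E$ is small up to depth $k$. By Lemma~\ref{birkhoff} and Proposition~\ref{congruence}, $X=L_g$ up to depth $k$.
\end{proof}

\subsubsection{Positivity}

\begin{Prop}\label{positive}
For all $\theta,h\in M$ we have $\Phi_\theta^{-1}(L_h)\ge0$.
\end{Prop}

\begin{proof}
Fix $k$ and put $\theta'=(k+1)\theta+\rho$. For $0<|e|\le k$, the integer $\pair{\theta'}{e}$ is nonzero, and it is negative exactly when $\pair{\theta}{e}$ is. So, up to depth $k$, we have $\E^0_{\theta'}=1$ and $\Phi_{\theta'}=\Phi_\theta$. By Proposition~\ref{stable}, for every fixed $h'$ and all large $N$,
\[
\Phi_\theta^{-1}(L_{N\theta'+h'})=z^{N\theta'+h'}\qquad\text{up to depth }k.
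\]
Choose $N$ so that this holds for $h'=0$ and for all $h'=h+Be$ with $|e|\le k$. Put $X=\Phi_\theta^{-1}(L_h)$, and apply $\Phi_\theta^{-1}$ to the expansion (L2) of $L_{N\theta'}L_h$. Comparing coefficients, we get
\[
v^{N\pair{\theta'}{e}}X_e=n^e_{N\theta',h}\in\N[v^{\pm1}],\qquad(|e|\le k).\qedhere
\]
\end{proof}

\begin{Lem}\label{domination}
Put $U=(\E^-_\theta)^{-1}$ and $V=(\E^0_\theta\E^+_\theta)^{-1}$. Then $0\le U\le\E^{-1}$ and $0\le V\le\E^{-1}$.
\end{Lem}

\begin{proof}
Let $a=N\rho$. Since $z^ay^dz^{-a}=v^{2N|d|}y^d$, the series $z^aHz^{-a}$ tends to $1$ when $N\to\infty$, for every pointed $H\in\cS_0$. By (L3) and (L4),
\[
\Phi_\theta^{-1}(L_a)\,z^{-a}=U\,\bigl(z^aU^{-1}z^{-a}\bigr),\qquad
z^a\,\Phi_\theta^{-1}(L_{-a})=\bigl(z^aV^{-1}z^{-a}\bigr)\,V .
\]
The left-hand sides are nonnegative by Proposition~\ref{positive}, and the right-hand sides tend to $U$ and $V$. So $U\ge0$ and $V\ge0$. Both series are pointed and $\E^{-1}=VU$, which gives the upper bounds.
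\end{proof}

\subsubsection{The main estimate}

Put $C=s\exp(1+\beta/2)$. For $\beta=1$ we have $C<5s$.

\begin{Prop}\label{bound}
Let $\theta,h\in M$, $X=\Phi_\theta^{-1}(L_h)$ and $k\ge1$. Then
\[
\sum_{|e|=k}X_e(1)\le
\begin{cases}
C^k&\text{if }h=\theta,\\
3\,C^k&\text{if }h=\varepsilon_j\text{ for some }j\in J.
\end{cases}
\]
\end{Prop}

\begin{proof}
Apply $\Phi_\theta^{-1}$ to (\ref{verma}) with $g=h$. The left-hand side becomes $Uz^hV$. By Proposition~\ref{positive}, every term on the right-hand side is nonnegative. Hence $0\le X\le Uz^hV$, that is,
\begin{equation}\label{key}
0\le X_e\le\sum_{d+f=e}v^{-\pair{h}{d}+\pair{h}{f}+\{d,f\}}\,U_dV_f .
\end{equation}
If $h=\theta$, the supports of $U$ and $V$ give $-\pair{h}{d}+\pair{h}{f}\ge0$ in every nonzero term. If $h=\varepsilon_j$ and $|e|=k$, this integer is at least $-k$.

We evaluate (\ref{key}) at $v=\sigma=\exp(-1/k)$. The Laurent polynomial $X_e$ is symmetric and has nonnegative coefficients, so $X_e(1)\le X_e(\sigma)$. Define real numbers $\gamma_d\ge0$ by the following identity in commuting variables:
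\[
\sum_d\gamma_d\,y^d=\prod_{a=1}^s\prod_{i\ge0}\bigl(1+\sigma^{2i+1}y^{c_a}\bigr).
\]
By (\ref{defE}) and (\ref{beta}), the value at $\sigma$ of the coefficient of $y^d$ in $\E^{-1}$ is at most $\sigma^{-\beta|d|^2/2}\gamma_d$. By Lemma~\ref{domination}, the same bound holds for $U_d$ and $V_d$. For $h=\theta$ we obtain
\begin{equation}\label{key2}
\sum_{|e|=k}X_e(1)\le\sigma^{-\beta k^2/2}\sum_{|d|+|f|=k}\gamma_d\gamma_f .
\end{equation}
For $h=\varepsilon_j$ the right-hand side must be multiplied by $\sigma^{-k}<3$.

Now $\sigma^{-\beta k^2/2}=\exp(\beta k/2)$. To bound the last sum, set every $y_p$ equal to $1/s$. Since $|c_a|\ge1$ and
\[
\sum_{i\ge0}\sigma^{2i+1}=\frac{1}{2\sinh(1/k)}\le\frac k2,
\]
we get $\sum_d\gamma_d\,s^{-|d|}\le\exp(k/2)$. So the sum in the right-hand side of (\ref{key2}) is at most $s^k\exp(k)$, and the result follows.
\end{proof}

\subsubsection{Proof of the theorem}\label{endproof}

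Put $\theta=g(m)$. By Lemma~\ref{factors}~(iii), $mR_m$ is the specialization at $v=1$ of $\Phi_\theta^{-1}(L_\theta)$. So (a) follows from Propositions~\ref{positive} and~\ref{bound}.

Let us prove (b). Define $Z_j$ by $\varphi_m^{-1}(z_j)=z_jZ_j$. Since $z_j=L_{\varepsilon_j}$, the coefficients of $Z_j$ are nonnegative, and their sum in depth $k$ is at most $3C^k$. We can therefore choose $\delta>0$, independent of $m$, such that $C\delta\le1/4$ and $|Z_j-1|\le1/2$ on the closed polydisc of radius $\delta$. On this polydisc the functions $G_p=\prod_jZ_j^{-b_{jp}}$ are bounded independently of $m$. By Cauchy's inequalities, so are their first derivatives on the polydisc of radius $\delta/2$.

Hence there is $\eta>0$, independent of $m$, such that for $|y_p|<\eta$ the map
\[
(w_p)_{p\in K}\longmapsto\bigl(y_p\,G_p(w)\bigr)_{p\in K}
\]
sends the closed polydisc of radius $\delta/2$ into itself with Lipschitz constant at most $1/2$. Its fixed point is a holomorphic function of $y$. The first equation of (\ref{Zsystem}) has a unique formal solution, so the Taylor series of this function is $u$. The second equation of (\ref{Zsystem}) then shows that $F_m$ is holomorphic and has no zero. Finally, (\ref{weyl}) and Proposition~\ref{bound} give
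\[
\left|\frac{P_m(y)}{F_m(y)}-1\right|=|R_m(u)-1|\le\sum_{k\ge1}(C\delta)^k\le\frac13 .
\]

It remains to prove (c), which says that $L(m)$ is real if and only if $R_m=1$. If $L(m)$ is real, all its tensor powers are simple \cite{H2}, so that $R_{m^N}=R_m^N$. Then $r_{m^N,e}\ge Nr_{m,e}$ for $e\neq0$, and (a) forces $r_{m,e}=0$.

For the converse, apply $\varphi_m^{-1}$ to the character of $L(m^N)\otimes L(m^{N'})$. By Proposition~\ref{positive}, each composition factor $L(m^{N+N'}y^e)$ contributes its highest monomial plus nonnegative terms. So we have the coefficientwise inequality
\begin{equation}\label{tensor}
\sum_e\bigl[L(m^N)\otimes L(m^{N'}):L(m^{N+N'}y^e)\bigr]\,y^e\le R_{m^N}R_{m^{N'}} .
\end{equation}
(The multiplicity is understood to be $0$ when $m^{N+N'}y^e$ is not dominant.) If $R_m=1$, the case $N=N'=1$ shows that $L(m)\otimes L(m)$ is simple. This completes the proof of Theorem~\ref{thm1}.

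\section{Weyl denominators}\label{sect4}

\subsection{Donaldson-Thomas invariants}

\begin{Def}
Let $\theta=g(m)$. The \emph{Weyl denominator} $\Delta_m\in\Z[[y]]$ is the inverse of the specialization of $D_{\theta,0}$ at $v=1$.
\end{Def}

Thus $\Delta_m$ is calculated from the middle factor $\E^0_\theta$ of (\ref{fact}) by the recursion of Lemma~\ref{birkhoff}. Let $\Gamma_m$ be the monoid generated by the support of $\E^0_\theta$. We say that $m$ is \emph{isotropic} if $\{\cdot,\cdot\}$ vanishes on $\Gamma_m$. This holds for instance when $\Gamma_m$ is contained in a ray.

The series $\E$ is the path-ordered product of the quantum cluster scattering diagram between the positive and the negative chamber. Taking a path of direction $-\rho$ which passes close to $\theta$, we see that $\E^0_\theta$ is an ordered product of functions attached to walls containing $\theta$. By induction on the depth, these functions are supported on $\Gamma_m$. Davison and Mandel \cite{DM} have proved that every wall function is a product of plethystic quantum dilogarithms whose arguments are symmetric Laurent polynomials times monomials $y^e$. Such a Laurent polynomial is an integer combination of the quantum integers $[n+1]=v^{-n}+v^{2-n}+\cdots+v^n$.

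When $m$ is isotropic the factors commute, and their result takes the following form. There are integers $\Omega_{e,n}\ (e\in\Gamma_m\setminus\{0\},\ n\ge0)$, almost all zero for each $e$, such that
\begin{equation}\label{DT}
(\E^0_\theta)^{-1}=\prod_{e,n}\ \prod_{a=0}^n\ \prod_{i\ge0}\bigl(1+(-1)^nv^{2a+2i+1-n}\,y^e\bigr)^{(-1)^n\Omega_{e,n}} .
\end{equation}
The Laurent polynomial $\sum_n\Omega_{e,n}[n+1]$ is the \emph{refined Donaldson-Thomas invariant} of dimension vector $e$ for the stability $\theta$.

\subsection{Statement and example}

\begin{Thm}\label{thm2}
Let $m$ be a dominant monomial and $N\ge1$.
\begin{itemize}
\item[\rm(a)] The series $R_{m^N}$ and $1/\Delta_m$ have the same coefficients in every depth $k<\sqrt{2N}$.
\item[\rm(b)] On the polydisc of Theorem~\ref{thm1}~{\rm(b)},
\[
\left|\frac{P_{m^N}(y)}{F_m(y)^N}-\frac1{\Delta_m(u)}\right|\le3\cdot4^{-\sqrt{2N}} .
\]
\item[\rm(c)] If $m$ is isotropic, then
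\[
\Delta_m=\prod_{e}\prod_{n\ge 1}\bigl(1+(-1)^n y^e\bigr)^{(-1)^{n+1}\lfloor (n+1)^2/4\rfloor\,\Omega_{e,n}} .
\]
\end{itemize}
\end{Thm}

Note that the error term in (b) does not depend on $m$, and that the invariants $\Omega_{e,0}$ do not appear in (c).

\begin{example}\label{kronecker}
The formula is easiest to see in rank two, where our proofs also apply (\S\ref{ssect-other}). Let $J=K=\{1,2\}$, with $y_1=z_2^b$, $y_2=z_1^{-b}$ and $b\ge2$. Then $\E=\mathbf{e}(y_1)\mathbf{e}(y_2)$. Take $\theta=(1,-1)$. The support of $\E^0_\theta$ lies on the ray of $e=(1,1)$, so we are in the isotropic case. Comparing the coefficients of $y^e$ in (\ref{fact}), we find
\[
(\E^0_\theta)_e=\frac{v^2\,(v^b-v^{-b})}{(1-v^2)^2}=-\frac{v\,[b]}{1-v^2}.
\]
Thus $\Omega_{e,b-1}=1$, in agreement with the fact that the stable representations of dimension $e$ form a projective space $\mathbb{P}^{b-1}$. It follows that
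\[
\Delta^{-1}=1+\lfloor b^2/4\rfloor\,y_1y_2+\cdots .
\]
For $b=2$ there is no other invariant on this ray, so $\Delta=1-y_1y_2$. Put $x=\varphi_\theta(z^\theta)$. Then $u_1u_2=x^{-2}$, and the theorem approximates $L_{N\theta}$ by $x^N/(1-x^{-2})$. The exact value \cite{BZ} is
\[
L_{N\theta}=\frac{x^{N}-x^{-N-2}}{1-x^{-2}},
\]
which is Weyl's formula for $SL_2$.
\end{example}

\subsection{Proof of the theorem}

Part (a) is the case $h=0$ of Proposition~\ref{stable}, specialized at $v=1$. It shows that the coefficients of $1/\Delta_m$ are nonnegative, and that their sum in depth $k$ is at most $C^k$. With the notation of \S\ref{endproof}, the left-hand side of (b) is then equal to
\[
\bigl|R_{m^N}(u)-\Delta_m(u)^{-1}\bigr|\le2\sum_{k\ge\sqrt{2N}}(C\delta)^k\le\frac83\cdot4^{-\sqrt{2N}} .
\]

Let us prove (c). The monomials $y^e\ (e\in\Gamma_m)$ satisfy $y^ey^f=y^{e+f}$. Fix $(e,n)$, and let $j$ be an integer with $-n<j\le0$ and $j\equiv n+1\pmod2$. The number of pairs $(a,i)$ in (\ref{DT}) such that $2a+2i+1-n=j$ is $(n+1-|j|)/2$, and no other nonpositive power of $v$ occurs there. Put
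\[
D=\prod_{e,n}\ \prod_{\substack{|j|<n\\ j\equiv n+1\ (2)}}\bigl(1+(-1)^nv^jy^e\bigr)^{(-1)^n\Omega_{e,n}(n+1-|j|)/2}.
\]
This series is pointed and symmetric. All the factors with $j\le0$ cancel in $D\,\E^0_\theta$, so this product is small. Hence $D=D_{\theta,0}$ by Lemma~\ref{birkhoff}. We conclude by setting $v=1$, because
\[
\sum_{\substack{|j|<n\\ j\equiv n+1\ (2)}}\frac{n+1-|j|}{2}=\left\lfloor\frac{(n+1)^2}{4}\right\rfloor .
\]

\section{Beyond $q$-characters}\label{sect5}

\subsection{Tensor products}

For two arbitrary simple modules, the composition multiplicities of the tensor product are unbounded already in depth one, as the powers of an exchange relation show. The situation is different when the two highest monomials lie on the same ray.

\begin{Thm}\label{thm3}
Put $\mu_e(N,N')=[L(m^N)\otimes L(m^{N'}):L(m^{N+N'}y^e)]$.
\begin{itemize}
\item[\rm(a)] For all $m$, $N$, $N'$ and $k$, we have $\sum_{|e|=k}\mu_e(N,N')\le(k+1)(5s)^k$.
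\item[\rm(b)] For fixed $m$ and $e$, the integer $\mu_e(N,N')$ takes a constant value $\mu_e$ when $N$ and $N'$ are large.
\item[\rm(c)] If $m$ is isotropic, then $\sum_e\mu_e\,y^e=1/\Delta_m$.
\end{itemize}
\end{Thm}

\begin{proof}
Part (a) follows from (\ref{tensor}) and Theorem~\ref{thm1}~(a).

Let $\theta=g(m)$, and write the specialization of $D_{\theta,Be}$ at $v=1$ as $y^eQ_e(y)$. Thus $Q_e$ has constant term $1$, and $Q_0=1/\Delta_m$. Fix $k$, and apply $\varphi_m^{-1}$ to the character of the tensor product. By Proposition~\ref{stable}, for large $N$ and $N'$ we get
\[
Q_0^2=\sum_e\mu_e(N,N')\,y^eQ_e\qquad\text{up to depth }k .
\]
This unitriangular system determines $\mu_e(N,N')$ for $|e|\le k$, which proves (b).

Suppose that $m$ is isotropic. By Lemma~\ref{birkhoff}, $Q_0$ is supported on $\Gamma_m$, and $Q_e=Q_0$ for $e\in\Gamma_m$. So the coefficients of $Q_0$ solve the system, and (c) follows.
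\end{proof}

\subsection{Other cluster algebras}\label{ssect-other}

Apart from Theorem~\ref{thm1}~(c), our arguments only use (\ref{beta}) and properties (L1)--(L4). In types $F_4$ and $G_2$ they therefore prove Theorem~\ref{thm1}~(a),~(b), Theorem~\ref{thm2} and Theorem~\ref{thm3} for the $(q,t)$-characters specialized at $t=1$ and for their structure constants. The corresponding statements for simple modules would follow from Hernandez's conjecture \cite[Conjecture 7.3]{H1}.

For the same reason, these results hold for every skew-symmetric quantum cluster algebra which has a maximal green sequence and a common triangular basis with nonnegative structure constants. One only has to replace $5s$ by $s\exp(1+\beta/2)$, and $\sqrt{2N}$ by $\sqrt{2N/\beta}$. This covers the acyclic cluster algebras \cite{KQ}, and the dual canonical bases of the quantum unipotent cells of symmetric Kac-Moody type \cite{Q2}.

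\begin{thebibliography}{FHOO2}
\footnotesize

\bibitem[AG]{AG} {\sc F. Ambrosino, D. Gaiotto}, {\em Renormalization group flow in Schur quantization}, arXiv:2503.16685.

\bibitem[BZ]{BZ} {\sc A. Berenstein, A. Zelevinsky}, {\em Triangular bases in quantum cluster algebras}, Int. Math. Res. Not. (2014), 1651--1688.

\bibitem[Br]{Br} {\sc T. Bridgeland}, {\em Scattering diagrams, Hall algebras and stability conditions}, Algebr. Geom. {\bf 4} (2017), 523--561.

\bibitem[DM]{DM} {\sc B. Davison, T. Mandel}, {\em Strong positivity for quantum theta bases of quantum cluster algebras}, Invent. Math. {\bf 226} (2021), 725--843.

\bibitem[FR]{FR} {\sc E. Frenkel, N. Reshetikhin}, {\em The $q$-characters of representations of quantum affine algebras and deformations of $W$-algebras}, Contemp. Math. {\bf 248} (1999), 163--205.

\bibitem[FHOO1]{FHOO1} {\sc R. Fujita, D. Hernandez, S.-j. Oh, H. Oya}, {\em Isomorphisms among quantum Grothendieck rings and propagation of positivity}, J. Reine Angew. Math. {\bf 785} (2022), 117--185.

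\bibitem[FHOO2]{FHOO2} {\sc R. Fujita, D. Hernandez, S.-j. Oh, H. Oya}, {\em Isomorphisms among quantum Grothendieck rings and cluster algebras}, arXiv:2304.02562.

\bibitem[FQ]{FQ} {\sc R. Fujita, F. Qin}, {\em Freezing operators in representation theory of quantum loop algebras}, arXiv:2601.00687.

\bibitem[Ga]{Ga} {\sc D. Gaiotto}, {\em $K_{\mathfrak q}$-algebras}, arXiv:2609.38702.

\bibitem[GHKK]{GHKK} {\sc M. Gross, P. Hacking, S. Keel, M. Kontsevich}, {\em Canonical bases for cluster algebras}, J. Amer. Math. Soc. {\bf 31} (2018), 497--608.

\bibitem[H1]{H1} {\sc D. Hernandez}, {\em Algebraic approach to $q,t$-characters}, Adv. Math. {\bf 187} (2004), 1--52.

\bibitem[H2]{H2} {\sc D. Hernandez}, {\em Simple tensor products}, Invent. Math. {\bf 181} (2010), 649--675.

\bibitem[HJ]{HJ} {\sc D. Hernandez, M. Jimbo}, {\em Asymptotic representations and Drinfeld rational fractions}, Compos. Math. {\bf 148} (2012), 1593--1623.

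\bibitem[HL1]{HL1} {\sc D. Hernandez, B. Leclerc}, {\em Cluster algebras and quantum affine algebras}, Duke Math. J. {\bf 154} (2010), 265--341.

\bibitem[HL2]{HL2} {\sc D. Hernandez, B. Leclerc}, {\em A cluster algebra approach to $q$-characters of Kirillov-Reshetikhin modules}, J. Eur. Math. Soc. {\bf 18} (2016), 1113--1159.

\bibitem[KKOP]{KKOP} {\sc M. Kashiwara, M. Kim, S.-j. Oh, E. Park}, {\em Monoidal categorification and quantum affine algebras II}, Invent. Math. {\bf 236} (2024), 837--924.

\bibitem[Ke]{Ke} {\sc B. Keller}, {\em Cluster algebras and derived categories}, in Derived categories in algebraic geometry, European Math. Soc., 2012, 123--183.

\bibitem[KQ]{KQ} {\sc Y. Kimura, F. Qin}, {\em Graded quiver varieties, quantum cluster algebras and dual canonical basis}, Adv. Math. {\bf 262} (2014), 261--312.

\bibitem[KS]{KS} {\sc M. Kontsevich, Y. Soibelman}, {\em Stability structures, motivic Donaldson-Thomas invariants and cluster transformations}, arXiv:0811.2435.

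\bibitem[Le]{Le} {\sc B. Leclerc}, {\em Imaginary vectors in the dual canonical basis of $U_q(\mathfrak n)$}, Transform. Groups {\bf 8} (2003), 95--104.

\bibitem[LP]{LP} {\sc K.-H. Lee, E. Park}, {\em Imaginary elements and crystals for quantum groups}, arXiv:2610.32040.

\bibitem[N]{N} {\sc H. Nakajima}, {\em Quiver varieties and $t$-analogs of $q$-characters of quantum affine algebras}, Ann. of Math. {\bf 160} (2004), 1057--1097.

\bibitem[Q1]{Q1} {\sc F. Qin}, {\em Triangular bases in quantum cluster algebras and monoidal categorification conjectures}, Duke Math. J. {\bf 166} (2017), 2337--2442.

\bibitem[Q2]{Q2} {\sc F. Qin}, {\em Analogs of dual canonical bases for cluster algebras from Lie theory}, arXiv:2407.02480.

\bibitem[Q3]{Q3} {\sc F. Qin}, {\em Bases for upper cluster algebras and tropical points}, J. Eur. Math. Soc. {\bf 26} (2024), 1255--1312.

\bibitem[Sa]{Sa} {\sc H. Sakamoto}, {\em Monoidal analog of cluster-tilting theory and monoidal reachability of acyclic cluster algebras}, arXiv:2611.34918.

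\bibitem[SW]{SW} {\sc L. Shen, D. Weng}, {\em Cluster structures on double Bott-Samelson cells}, Forum Math. Sigma {\bf 9} (2021), e66.

\bibitem[VV]{VV} {\sc M. Varagnolo, E. Vasserot}, {\em Perverse sheaves and quantum Grothendieck rings}, in Studies in memory of Issai Schur, Progr. Math. {\bf 210}, Birkh\"auser, 2003, 345--365.

\end{thebibliography}
\end{document}
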